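\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Circuits for filled Julia sets]{Quadratic filled Julia sets have polynomial-size circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the filled Julia set of every quadratic polynomial can be drawn with precision $2^{-n}$ by a Boolean circuit of size polynomial in $n$. This includes all quadratic Cremer Julia sets, whose time complexity can be arbitrarily high.
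\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Julia sets of quadratic polynomials}
We need only the basic vocabulary of complex dynamics, for which see \cite{Mil}. Let $f_c(z)=z^2+c$. The \emph{filled Julia set} $K_c$ is the set of points with bounded orbit, and the \emph{Julia set} is $J_c=\partial K_c$. The Mandelbrot set $\cM$ consists of those $c$ for which $0\in K_c$, or equivalently, for which $K_c$ is connected. A parameter is \emph{hyperbolic} if $c\notin\cM$ or if $f_c$ has an attracting (possibly superattracting) cycle in $\CC$.

An indifferent cycle is \emph{parabolic} if its multiplier is a root of unity. Otherwise it is a \emph{Siegel} cycle if it is linearizable, and a \emph{Cremer} cycle if it is not. By the theorems of Fatou and Sullivan, $K_c$ has interior exactly when $f_c$ has an attracting, parabolic or Siegel cycle. In all other cases $J_c=K_c$.

\subsection*{Complexity of subsets of the plane}
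Let $S\subset\CC$ be compact, and fix a square containing its $1$-neighborhood. A \emph{pixel} at precision $2^{-n}$ is a point of $2^{-n-2}(\ZZ+i\ZZ)$ in this square. It is specified by $O(n)$ bits.

\begin{defn}
A Boolean function on pixels \emph{draws $S$ with precision $2^{-n}$} if it equals $1$ when $\dist(z,S)\le 2^{-n}$ and equals $0$ when $\dist(z,S)\ge 2\cdot2^{-n}$. The set $S$ has \emph{polynomial-size circuits} if for every $n$ such a function is computed by a Boolean circuit of size $n^{O(1)}$.
\end{defn}

In the usual model for Julia sets, a single Turing machine must compute such a function for every $n$. It reads the coefficients of the polynomial from an oracle, at unit cost per digit. If it runs in time $n^{O(1)}$, the set is called \emph{poly-time}. Poly-time sets have polynomial-size circuits. Conversely, having polynomial-size circuits means being poly-time once a string of $n^{O(1)}$ bits of advice is supplied for each resolution \cite{AB}. A counting argument shows that some compact sets require circuits of exponential size.

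\subsection*{Statements of Results}
Our main result is the following.

\begin{thm}\label{mainthm}
For every $c\in\CC$ the filled Julia set $K_c$ has polynomial-size circuits. Moreover, there is an absolute constant $C$ such that, for every non-hyperbolic $c$ and every $n\ge1$, the set $K_c$ is drawn with precision $2^{-n}$ by a circuit of size at most $Cn^C$.
\end{thm}

Let us place this among the known results. Binder, Braverman and Yampolsky \cite{BBY} proved that filled Julia sets with empty interior are computable. Their algorithm comes with no time bound, and they asked for efficient algorithms in the Cremer case and for a classification of Julia sets by computational hardness. Braverman and Yampolsky \cite{BY2} extended computability to all filled Julia sets.

Polynomial time has been achieved for hyperbolic \cite{Br1,Ret}, parabolic \cite{Br2}, non-recurrent \cite{Du} and Collet--Eckmann \cite{DY2} maps, and for the Feigenbaum map \cite{DY1}. Each of these proofs uses some form of expansion or self-similarity. On the other hand, no time bound holds in general. There are Julia sets of arbitrarily high time complexity among Siegel \cite{BBY2}, real \cite{RY} and Cremer \cite{DY3} quadratics.

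Theorem \ref{mainthm} makes no assumption on the dynamics. In particular, it requires no arithmetic condition on the rotation number and no a priori bounds for renormalization. We know of no earlier subexponential bound on circuit size valid for all Cremer parameters, or for all infinitely renormalizable ones. The theorem also locates the source of the lower bounds in \cite{RY,DY3}. At each resolution the machine lacks only polynomially many bits, and once these are known, every pixel is easy. Since hyperbolic and parabolic Julia sets are poly-time, we obtain:

\begin{cor}
If $f_c$ has no Siegel disk, then $J_c$ has polynomial-size circuits.
\end{cor}

The proof rests on a dynamical estimate, which is a quantitative relative of Sullivan's theorem on wandering domains. It does not depend on how long the orbit takes to escape.

\begin{thm}\label{depththm}
There is an absolute constant $C$ such that if $c\in\cM$, $n\ge1$ and $\dist(z,K_c)\ge2^{-n}$, then
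$$|f_c^k(z)|\ge 2^{-Cn^4}\qquad\text{for all }k\ge0.$$
\end{thm}

Several ideas below come from elsewhere. Replacing long stretches of an orbit by power series goes back to \cite{Br2,DY1}. Comparing the hyperbolic area of a wandering set with the bounded area defect created by the critical values is the method of Ye's proof of Sullivan's theorem \cite{Ye}; see also \cite{PRW}. We use a finite-time, averaged version of it. Lemma \ref{return} is a variant of an argument of Przytycki \cite{Prz}, and pull-back estimates based on the absence of attracting cycles are used in \cite{LPS}.

\section{Proof of the Main Theorem}

\subsection*{Idea of the proof}
We cut the orbit of a pixel into $O(n)$ pieces. Each piece maps a small part of one disk, called a \emph{station}, univalently into another station, and magnifies the pixel relative to its station. A piece is stored as a Taylor polynomial, so its length does not matter. The difficulty is to make do with polynomially many stations.

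To this end we follow a small disk until the critical orbit obstructs its pull-back. It may be that the disk has passed the critical point at a distance comparable to its size. By Theorem \ref{depththm}, there are few places where this can happen. Otherwise the critical orbit has approached the disk in many tiny steps, as it does near a parabolic point. We show that an iterate $f^q$ from a short list is then close to a translation near the disk. This allows us to find the disk on one of a few trajectories of the vector fields $\omega(f^q(z)-z)$, $|\omega|=1$.

\subsection*{Notation and standard estimates}
Let $c\in\cM$, $f=f_c$ and $K=K_c$. We write $z_k=f^k(z)$ for the orbit of a point $z$, and $x_k=f^k(0)$ for the critical orbit. The letter $C$ denotes large absolute constants. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. A quantity is \emph{polynomially bounded} if it is at most $Cn^C$. By ``Koebe'' we mean the growth, distortion and one-quarter theorems. Euclidean disks are denoted $D(z,r)$.

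Let $G$ be the Green function of $K$, so that $G\circ f=2G$. For $m\ge-1$ put
$$X_m=\{G<2^{-m}\}.$$
These are nested Jordan domains containing $K$, symmetric about $0$, and $f^{-1}(X_m)=X_{m+1}$. We denote by $\rho_m$, $d_m$, $B_m(z,s)$ and $A_m$ the density, distance, balls and area of the hyperbolic metric of $X_m$ with curvature $-1$. Let $\delta_m=2/\rho_m(0)$ be the conformal radius of $X_m$ at $0$.

We have $K\subset\overline{D(0,2)}$, $X_0\subset D(0,6)$ and $\delta_0\asymp1$. The mutual distances of $K,\partial X_2,\partial X_1,\partial X_0,\partial X_{-1}$ are bounded below by an absolute constant. Koebe, applied to the inverse B\"ottcher map, shows that every $w\in\partial X_{m+1}$ is within $C\dist(w,K)\le C|w|$ of $\partial X_m$. Hence
$$\delta_m\ge\delta_{m+1}\gtrsim\delta_m.$$
Koebe also gives
\begin{equation}\label{growth}
D(0,\delta_m/4)\subset X_m,\qquad B_m(0,s)\subset D(0,\delta_me^{2s}/4).
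\end{equation}

In uniformizing coordinates, $f:X_{m+1}\to X_m$ is the map $w\mapsto w^2$. Therefore
\begin{equation}\label{square}
\tanh\frac{d_m(f(z),c)}2=\tanh^2\frac{d_{m+1}(z,0)}2,\qquad
\frac{\rho_m(f(z))|f'(z)|}{\rho_{m+1}(z)}=\tanh d_{m+1}(z,0).
\end{equation}
The geodesic from $w$ to $-w$ passes through $0$. Thus $f$ is injective on every ball $B_m(z,s)$ that omits $0$.

Define a measure on $X_m$ by $d\nu_m=\cosh^{-2}(d_m(\cdot,0))\,dA_m$. By \eqref{square}, if $f$ is injective on $F\subset X_{m+1}$, then
\begin{equation}\label{area}
A_{m+1}(F)=A_m(f(F))+\nu_{m+1}(F).
\end{equation}
The same holds without injectivity if the image is counted with multiplicity. Integration in polar coordinates and \eqref{growth} give
\begin{equation}\label{tail}
\nu_m(X_m\setminus B_m(0,s))=\frac{2\pi}{\cosh s},\qquad \nu_m(X_m\setminus D(0,r))\le2\pi\sqrt{\delta_m/r}.
\end{equation}

A normal family argument gives the following rigidity property.
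\begin{itemize}
\item[(R)] For each $s>0$ there is $\ve>0$ with this property. Suppose a holomorphic map $\chi$ between hyperbolic disks has hyperbolic derivative at least $1-\ve$ at $w$. Then $\chi$ is univalent on $B(w,s+1)$, its hyperbolic derivative there is at least $3/4$, and $\chi(B(w,s'+1))\supset B(\chi(w),s')$ for all $s'\le s$.
\end{itemize}

\begin{lem}\label{whitney}
Let $d=\dist(z,K)>0$. On $D(z,d/10)$ the function $G$ varies by a factor less than $2$, so the forward images of this disk are pairwise disjoint. If $z_k\in X_{-1}$, then $f^k$ is univalent on this disk, and
$$\tfrac1{40}\,d\,|Df^k(z)|\le\dist(z_k,K)\le4\,d\,|Df^k(z)|.$$
\end{lem}

\begin{proof}
Let $\Phi$ be the B\"ottcher map. A branch of $\log\Phi$ on $D(z,d)$ has positive real part $G$. The first claim is Harnack's inequality. By the Schwarz lemma, $|\log\Phi-\log\Phi(z)|\le\frac29G(z)$ on $D(z,d/10)$. So if $2^kG(z)<2$, then $\Phi\circ f^k=\Phi^{2^k}$ is injective there. The two inequalities follow from Koebe, applied to $f^k$ on $D(z,d/10)$ and to its inverse branch on $D(z_k,\dist(z_k,K))$.
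\end{proof}

When $\dist(z,K)\ge2^{-n}$ we put $E=D(z,2^{-n}/20)$ and $E_k=f^k(E)$. These sets are pairwise disjoint. Suppose $z_k\in X_{m+1}$ with $m\ge0$. Then $f^k$ maps $D(z,2^{-n}/10)$ univalently into $X_m\setminus\{0\}$, and so
\begin{equation}\label{tube}
E_k\subset B_m(z_k,\log3),\qquad |w|\asymp|z_k|\ \text{ for }w\in E_k,\qquad A_0(E)\gtrsim4^{-n}.
\end{equation}

\subsection*{Distance from the critical point}

\begin{lem}\label{average}
Let $\mu\ge1$, and let $F\subset X_{2\mu}$ be open. Suppose that the map $(w,k)\mapsto f^k(w)$ is at most two-to-one on $F\times\{0,\dots,2\mu-1\}$. Put $W_m=\bigcup_{k<2\mu-m}f^k(F)$. Then
$$A_\mu(F)\lesssim\frac1\mu\Big(1+\sum_{m=1}^{2\mu-1}\nu_m(W_m)\Big).$$
In particular, $A_\mu(F)\lesssim1$.
\end{lem}

\begin{proof}
Count images with multiplicity. For $\mu\le M<2\mu$, iteration of \eqref{area} gives
$$A_\mu(F)\le A_M(F)=A_0(f^M(F))+\sum_{k<M}\nu_{M-k}(f^k(F)).$$
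Sum over $M$. The first terms add up to at most $2A_0(X_1)\lesssim1$. The terms with $M-k=m$ have distinct values of $k$, so they add up to at most $2\nu_m(W_m)$.
\end{proof}

\begin{lem}\label{return}
Let $z\notin K$, and suppose that $z$ and $z_p$ lie in $D(0,r)$, where $p\ge1$ and $r<1$. If $\ell$ is an integer with $2^\ell\ge\log(1/r)$ and $\ell\ge0$, then $\delta_{\ell p}\lesssim r$.
\end{lem}

\begin{proof}
Let $C_1\ge\delta_0$ be a large constant. We claim that $\delta_{\mu+p}^2\le C_1r\delta_\mu$ for all $\mu\ge0$. If this fails, then $\delta_\mu\ge\delta_{\mu+p}>C_1r$. By \eqref{square} and the Schwarz lemma, the $d_\mu$-diameter of $f^p(D(0,3r))$ is at most $Cr^2/\delta_{\mu+p}^2\le Cr/(C_1\delta_\mu)$. This set contains $z_p$, so for large $C_1$ it lies in $D(0,2r)$. Then the orbit of $z$ is bounded, a contradiction.

The numbers $u_i=\log(\delta_{ip}/(C_1r))$ therefore satisfy $2u_{i+1}\le u_i$ and $u_0\le\log(1/r)$. Hence $u_\ell\le1$.
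\end{proof}

Let $\tau(j)$ be the least $m\ge0$ with $\delta_m\le2^{-j}$, or $\infty$ if there is none. When it is finite, $\delta_{\tau(j)}\asymp2^{-j}$. Put $h=C_0n$, where $C_0$ is a sufficiently large absolute integer.

\begin{proof}[Proof of Theorem \ref{depththm}]
Suppose that the orbit of $z$ enters $D(0,2^{-H})$, where $H\ge2$ is an integer. Put
$$\ell=\lceil\log_2H\rceil,\qquad L=10\,\ell h(h+\ell).$$
We will show that $H\lesssim nL$, which implies $H\lesssim n^4$. We may assume $H>100L$.

Let $T(j)$ be the first time the orbit enters $D(0,2^{-j})$. Since a point of $D(0,2^{-H})$ escapes, \eqref{growth} shows that $\tau(j)$ is finite for $j\le H-h$. For such $j$ we have $D(0,2^{-H})\subset X_{\tau(j)+2}$, and so $z_k\in X_{\tau(j)+2}$ for all $k\le T(H)$.

\step{Step 1: $\tau$ grows exponentially.}
Let $5h\le j\le H-2h$, and put $T=T(j)$, $a=\tau(j-2h)$, $b=\tau(j+h)$. Note that $a<b$. We claim that there is $k<T$ with
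\begin{equation}\label{earlier}
T-k\le2(b-a)\quad\text{and}\quad|z_k|<2^{-j+3h}.
\end{equation}
Suppose not. For an integer $0\le u<b-a$ put
$$m_k=\min\big(b,\ \max(a,\ a+T-u-k)\big).$$
Then $m_k\le m_{k+1}+1$ and $m_T=a$. By \eqref{area} and the monotonicity of $A_m$ in $m$,
$$4^{-n}\lesssim A_0(E)\le A_a(E_T)+\sum_{k<T}\nu_{m_{k+1}+1}(E_k).$$
Here $A_a(E_T)\lesssim4^{-2h}$, because $|z_T|<2^{-j}$ and $\delta_a\asymp2^{-j+2h}$. We estimate the sum using \eqref{tail}, \eqref{tube} and the disjointness of the $E_k$.

All $k<T$ have $|z_k|\ge2^{-j}$. So the terms with $m_{k+1}=b$ contribute at most $C2^{-h/2}$. In the remaining terms $T-k\le2(b-a)$, and hence $|z_k|\ge2^{-j+3h}$. The union of the corresponding sets $E_k$ has $\nu_{m+1}$-measure at most $C2^{-h/2}$ for every $m\ge a$. This bounds the terms with $m_{k+1}=a$.

For $a<m<b$, at most one $k$ has $m_{k+1}=m$, and different values of $u$ give different $k$. Summed over $u$, these terms contribute at most $C2^{-h/2}$ for each $m$. There are fewer values of $m$ than of $u$. Averaging over $u$ therefore gives $4^{-n}\lesssim2^{-h/2}$, which is false. This proves \eqref{earlier}.

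Lemma \ref{return} with $p=T-k$ now gives $\ell p\ge\tau(j-4h)$. Consequently
\begin{equation}\label{late}
T(j)\ge\tau(j-4h)/\ell,
\end{equation}
and $\tau(j+h)\ge(1+\frac1{2\ell})\tau(j-4h)$. Using the last inequality $2\ell(h+\ell)$ times, we obtain
\begin{equation}\label{exp}
\tau(j+L)\ge2^h\ell\,\tau(j)\qquad\text{for }h\le j\le H-h-L.
\end{equation}

\step{Step 2: the metric at $z$ grows.}
Let $h\le j\le H-h-4L$, $M=\tau(j)\ge1$ and $M'=\tau(j+4L)$. We claim that
\begin{equation}\label{progress}
\rho_{M'}(z)>(1+\ve_0)\rho_M(z)
\end{equation}
for an absolute constant $\ve_0>0$. Suppose not. Let $s_0$ be a large absolute constant and $F=B_{M'}(z,s_0)$. If $\ve_0$ is small in terms of $s_0$, then (R) gives $A_M(F)\ge\frac12A_{M'}(F)=\pi(\cosh s_0-1)$.

For $0\le k<2M$, the set $f^k(F)$ lies in $B_{M'-2M}(z_k,s_0)$. If these balls were disjoint, at most one of them would contain $0$, and Lemma \ref{average} would give $A_M(F)\lesssim1$. This is impossible for large $s_0$. So there are $k\ge0$ and $p\ge1$ with
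\begin{equation}\label{nearper}
k+p<2M,\qquad d_{M'-2M}(z_k,z_{k+p})<2s_0.
\end{equation}

Next apply Lemma \ref{average} to $E$, with $\mu=\lfloor M'/8\rfloor\gtrsim2^h$. The constant term and the terms with $m<2^{-h/2}\mu$ contribute at most $C2^{-h/2}$. If every other $W_m$ missed $B_m(0,h/10)$, then \eqref{tail} would give $4^{-n}\lesssim e^{-h/10}$, which is false. So there are $m$ and $T$ with
$$m\ge2^{-h/2}\mu\ge\tau(j+3L),\qquad T+m<M'/4,\qquad d_m(z_T,0)\le h/10+\log3.$$
By \eqref{growth}, the ball $B_m(0,h/5)$ lies in $D(0,r)$, where $r=2^{-j-3L+h}$. Then \eqref{late} and \eqref{exp} give $T\ge\tau(j+L)/\ell\ge2M>k$.

Since $M'-2M-T\ge m$, the Schwarz lemma and \eqref{nearper} give $d_m(z_T,z_{T+p})<2s_0$. Thus $z_T$ and $z_{T+p}$ both lie in $D(0,r)$, and $\delta_{\ell p}\lesssim r$ by Lemma \ref{return}. But $\ell p\le2\ell M\le\tau(j+L)$, so $\delta_{\ell p}\gtrsim2^{-j-L}$. This contradiction proves \eqref{progress}.

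Finally, $1\lesssim\rho_m(z)\lesssim2^n$ for $m\le\tau(H-h)$, because $E\subset X_m$. So \eqref{progress} can be applied at most $Cn$ times in succession, and $H\lesssim nL$.
\end{proof}

From now on $H\lesssim n^4$ is an integer such that $2^{-H}$ is a lower bound as in Theorem \ref{depththm}, and
$$b=\tau(H+h),$$
which may be infinite. The next lemma will show that only the first $b+2$ points of the critical orbit matter at precision $2^{-n}$.

\begin{lem}\label{deep}
Let $b<\infty$, $\dist(z,K)\ge2^{-n}$, $s\le t$ and $z_t\in X_{b+2}$. Then the branch of $f^{-(t-s)}$ sending $z_t$ to $z_s$ is holomorphic on $B_b(z_t,2)$.
\end{lem}

\begin{proof}
By Theorem \ref{depththm}, \eqref{tail} and \eqref{tube}, we have $\sum_{k<t}\nu_{b+1}(E_k)\lesssim2^{-h/2}$. By \eqref{area}, $A_b(E_{k+1})\ge A_b(E_k)-\nu_{b+1}(E_k)$. Hence $A_{b+1}(E_k)\ge A_b(E_k)\gtrsim4^{-n}$ for all $k\le t$. Since $E_k\subset B_{b+1}(z_k,\log3)$, it follows that
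$$\sum_{k<t}\cosh^{-2}d_{b+1}(z_k,0)\lesssim4^n2^{-h/2}.$$
The hyperbolic derivative of $f^{t-s}:X_{b+t-s}\to X_b$ at $z_s$ is
$$\prod_{s\le k<t}\tanh d_{b+t-k}(z_k,0)\ge\prod_{k<t}\tanh d_{b+1}(z_k,0).$$
This is as close to $1$ as we wish when $C_0$ is large. Now apply (R).
\end{proof}

\subsection*{The critical orbit}
In this subsection and the next, we assume that $f$ has no attracting cycle. In particular, no iterate of $f$ maps a bounded topological disk compactly into itself, and $x_k\neq0$ for $k\ge1$. Let $\psi_i$ be the branch of $f^{-(i-1)}$ with $\psi_i(x_i)=x_1=c$.

\begin{lem}\label{fatou}
There is an absolute constant $s_1$ with the following property. If $m\ge0$ and $x_k\notin B_m(0,s_1)$ for $1\le k<I$, then $\psi_I$ is holomorphic on $B_m(x_I,1)$.
\end{lem}

\begin{proof}
Let $a_i$ be the largest radius such that $\psi_i$ is holomorphic on $B_m(x_i,a_i)$. Choose $i\le I$ for which $a=a_i$ is smallest, and suppose $a<1$.

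The branch $\psi_i$ is obtained by extracting $i-1$ square roots. Suppose that the $j$-th is the first which cannot be continued to a neighborhood of the closure of $B_m(x_i,a)$. Then the preceding composition takes the value $c$ at a point of the boundary circle. That point is $f^{j-1}(c)=x_j$, and the composition coincides with $\psi_j$ near it.

By minimality, $\psi_j$ is holomorphic on $B_m(x_j,a)$. It therefore extends to $W=B_m(x_i,a)\cup B_m(x_j,a)$, with $\psi_j(x_i)=x_{i-j+1}$. The hyperbolic distance in $W$ between the two centers is bounded by an absolute constant, and $\psi_j(W)\subset X_{m+j-1}$. Hence $d_{m+j-1}(c,x_{i-j+1})\lesssim1$. By \eqref{square}, $d_m(0,x_{i-j})\le d_{m+j}(0,x_{i-j})\lesssim1$. Since $1\le i-j<I$, this is a contradiction for large $s_1$.
\end{proof}

Fix a small absolute constant $\ve_1>0$. A \emph{block} is an interval $[m,m']$ of non-negative integers with $\delta_m\le(1+\ve_1)\delta_{m'}$. Its \emph{period} is the least $q\in[1,m'-m]$ with $x_q\in B_m(0,s_1)$, if such a $q$ exists.

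\begin{lem}\label{block}
Let $[m,m']$ be a block, $1\le i\le m'-m$ and $\sigma_i=\delta_m^2|Df^{i-1}(c)|$. Then
\begin{itemize}
\item[(a)] $\psi_i$ is holomorphic on $D(x_i,\sigma_i/C)$;
\item[(b)] $\diam f^i(B_m(0,s_1))\lesssim\sigma_i$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $D=D(0,\eta\delta_m)$, where $\eta$ is a small absolute constant. By \eqref{square} and the Schwarz lemma, $f^k(D)\subset B_m(x_k,C\eta^2)$ for $1\le k\le m'-m$. If this ball contained $0$, then $f^k$ would map $D$ compactly into itself. So it omits $0$, and $f$ is injective on it. Hence $f^{i-1}$ is univalent on $f(D)=D(c,\eta^2\delta_m^2)$, and (a) follows from Koebe.

(b) Put $s=s_1+2$, $U=B_{m'}(0,s)$ and $U'=B_{m'}(0,s+2)$. By (R), we may choose $\ve_1$ so that $B_m(0,s')\subset B_{m'}(0,s'+1)$ for all $s'\le s+1$. Call $k\in[1,m'-m]$ a \emph{return} if $x_k\in B_m(0,s)$.

At a return, $f^k(U')\subset B_{m'-k}(0,2s+3)$. By \eqref{square}, the next application of $f$ contracts the hyperbolic metric there by the factor $\tanh(2s+3)<1$. So if a return $k$ is preceded by sufficiently many others, then
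$$f^k(U')\subset B_m(x_k,1/2)\Subset B_m(0,s+1)\subset U',$$
which is impossible. Thus the number of returns is bounded by an absolute constant.

If $k\ge1$ is not a return, then $f$ is injective on $B_m(x_k,s)\supset f^k(U)$. Hence $f^i$ is at most $p$-valent on $U$, for an absolute constant $p$. Cartwright's theorem \cite[Theorem 2.3]{Hay} states that a $p$-valent function $\sum a_kw^k$ in the unit disk is bounded at $w$ by $A(p)\max_{k\le p}|a_k|\,(1-|w|)^{-2p}$. Apply it to $f^i-x_i$, in a uniformizing coordinate of $U$ centered at $0$. By the proof of (a) and Koebe, $|f^i-x_i|\lesssim\sigma_i$ on $D(0,\eta\delta_m/2)$, so the first coefficients are $O(\sigma_i)$. Since $B_m(0,s_1)\subset B_{m'}(0,s-1)$, this proves (b).
\end{proof}

We also need a minimum modulus estimate of the classical type.

\begin{lem}\label{minmod}
Let $u$ be holomorphic in the unit disk, with $|u|\le1$ and $|u(0)|\ge e^{-\lambda}$, $\lambda\ge1$. Every interval of length $\ve$ in $[0,1-\ve]$ contains an interval of length $1/L$, where $L=C\lambda^3\ve^{-4}$, such that $|u'(w)/u(w)|\le L$ and $|u(w)|\ge e^{-L}$ whenever $|w|$ lies in it.
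\end{lem}

\begin{proof}
Write $u=Be^{-v}$, where $B$ is a Blaschke product with zeros $a$ and $\operatorname{Re}v\ge0$. Then $\sum(1-|a|)\le\lambda$ and $\operatorname{Re}v(0)\le\lambda$. At most $2\lambda/\ve$ zeros have $|a|\le1-\ve/2$. So there is a subinterval of length $\kappa=\ve^2/(20\lambda)$ at distance at least $\kappa$ from every $|a|$. For $|w|$ in this subinterval,
$$\Big|\frac{B'}B\Big|\le\sum\frac{1-|a|^2}{|w-a||1-\bar aw|}\le\frac{2\lambda}{\kappa^2},\qquad
-\log|B|\le\sum\frac{1-|a|^2}{2|w-a|^2}\le\frac\lambda{\kappa^2}.$$
Also $\operatorname{Re}v\le2\lambda/\ve$ and $|v'|\le2\lambda/\ve^2$. Take $L=4\lambda/\kappa^2$.
\end{proof}

\subsection*{Stations}
Let $r_*$ be a small absolute constant. Call a pair $(y,r)$ \emph{admissible} if $y$ lies on the forward orbit of a point $z$ with $\dist(z,K)\ge2^{-n}$, and
$$0<2^{-n}r\le\dist(y,K)\le r\le r_*.$$

\begin{prop}\label{stations}
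There are a polynomially bounded number $N$ and a family $\cS$ of at most $N$ disks with the following property. For every admissible pair $(y,r)$ there are $k\ge0$ and $S\in\cS$ such that $f^k$ is univalent on $D(y,4r)$,
$$f^k(D(y,2r))\subset S\cap X_{-1},\qquad\text{and}\qquad\frac{\rad S}N\le r|Df^k(y)|\le1.$$
\end{prop}

\begin{proof}
Partition the integers in $[0,b+2]$ into $P\lesssim H+h$ blocks, once and for all. If $b=\infty$, then $\delta_m>2^{-H-h}$ for all $m$, so the same bound on $P$ holds. In that case the last block is infinite, and we apply Lemma \ref{block} to its finite initial segments.

Fix an admissible pair, and put $r_k=r|Df^k(y)|$.

\step{Step 1: a stopping time.}
Let $R_k$ be the radius of the largest disk about $y_k$ on which the branch of $f^{-k}$ sending $y_k$ to $y$ is holomorphic; $R_0=\infty$. Choose large absolute constants $A$ and $A'\gg A$. Let $t$ be the first time at which
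$$|y_t|\le A'r_t\qquad\text{or}\qquad R_t<4Ar_t.$$
For $k<t$, Koebe gives $\dist(y_k,K)\le4r_k<4|y_k|/A'$, so $y_k\in X_2$. Since $y$ escapes, $t$ is finite. Moreover, $f$ is univalent on $D(y_k,|y_k|)$, so for $k<t$
$$R_{k+1}\ge\tfrac14|f'(y_k)|\min(R_k,|y_k|)\ge Ar_{k+1}.$$
Thus $y_k\in X_1$ and $R_k\ge Ar_k$ for all $k\le t$. Also $r_k\le8/A$, since $R_k\le|y_k-c|\le8$ for $k\ge1$. By Koebe, for each $k\le t$ the map $f^k$ is univalent on $D(y,4r)$, and $f^k(D(y,2r))\subset D(y_k,8r_k)\subset X_{-1}$.

It is therefore enough to produce a list of pairs $(p,\varsigma)$, of polynomially bounded length and independent of $(y,r)$, such that for some $k\le t$ and some pair in the list
\begin{equation}\label{goal}
\frac{|y_k-p|+r_k}{\varsigma}\quad\text{and}\quad\frac{\varsigma}{r_k}\quad\text{are polynomially bounded.}
\end{equation}
The stations are then the disks $D(p,Cn^C\varsigma)$.

We first put on the list the pairs $(0,2^i)$ with $-H\le i\le3$. Since $|y_k|\ge2^{-H}$, one of these satisfies \eqref{goal} whenever
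\begin{equation}\label{critical}
|y_k|/r_k\ \text{ is polynomially bounded for some }k\le t.
\end{equation}
We may thus assume that $|y_t|>A'r_t$. Then $R:=R_t\asymp r_t$, and $D(y_t,8R)\subset X_0$.

\step{Step 2: records.}
For $0\le j\le t$, let $\varphi_j$ be the branch of $f^{-j}$ with $\varphi_j(y_t)=y_{t-j}$. Let $R(j)$ be the radius of the largest disk about $y_t$ on which $\varphi_j$ is holomorphic, and hence univalent. This radius decreases from $R(0)=\infty$ to $R(t)=R$. Call $j$ a \emph{record} if $R(j)<R(j-1)$.

Since $\varphi_j^2=\varphi_{j-1}-c$, at a record we have $|x_j-y_t|=R(j)$ and $\varphi_{j-1}(x_j)=c$. So $\varphi_{j-1}=\psi_j$ near $x_j$. Let $e_j$ be the Euclidean radius of the largest disk about $x_j$ on which $\psi_j$ is holomorphic. Then $e_j\ge R(j-1)-R(j)$.

Let $\Lambda$ be a large, polynomially bounded number, to be fixed below. Suppose that some record has $R(j)\le8R$ and $e_j\ge R/\Lambda$. Apply Koebe to $\varphi_{j-1}$ in $D(y_t,R(j))$ and to $\psi_j$ in $D(x_j,R/\Lambda)$, passing through the point of $[y_t,x_j]$ at distance $R/(2\Lambda)$ from $x_j$. We get $|y_{t-j+1}-c|\lesssim\Lambda^2r_{t-j+1}$. Since $y_{t-j+1}-c=y_{t-j}^2$ and $r_{t-j+1}=2|y_{t-j}|r_{t-j}$, this gives $|y_{t-j}|\lesssim\Lambda^2r_{t-j}$, and \eqref{critical} holds. So from now on we assume that
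\begin{equation}\label{gradual}
R(j-1)-R(j)\le e_j<R/\Lambda\qquad\text{for every record with }R(j)\le8R.
\end{equation}

\step{Step 3: many records belong to one block.}
Put $J=\min(t,b+2)$. We claim that $R(J)<4R$. Otherwise $J=b+2<t$, and $\varphi_J$ maps $D(y_t,4R)$ into $X_{b+2}$. Then $\varphi_J(D(y_t,2R))\subset B_b(y_{t-J},\log3)$. Lemma \ref{deep} gives $R(t)\ge2R$, which is false.

So $R(j)$ crosses $[4R,8R]$ as $j$ runs from $0$ to $J$, in steps smaller than $R/\Lambda$. Take $\Lambda\ge P$. Then the steps between different blocks account for a length at most $R$, and some block $[m,m']$ accounts for a length at least $3R/P$. Put
$$\ve=\frac1{2P},\qquad R'=\min(R(m),8R),\qquad\delta=\delta_m.$$
Call a record \emph{good} if $R'-6\ve R<R(j)\le R'-\ve R$. Good records satisfy $m<j\le m'$, and their radii $R(j)$ are $(R/\Lambda)$-dense in this interval.

Let $j$ be good and $i=j-m$. The map $\varphi_m$ sends $D(x_j,\ve R)$ univalently into $X_m$. It takes $x_j$ to $x_i$, and $\psi_j=\psi_i\circ\varphi_m$ near $x_j$. If the block had no period smaller than $i$, then Lemma \ref{fatou} would give $e_j\ge\ve R/3$. This contradicts \eqref{gradual} for large $\Lambda$. So the block has a period $q$, and $j>m+q$. Applying this to the first good record, we find that
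$$R(q)>R'-\ve R.$$

Let $\gamma$ be the $d_m$-geodesic from $0$ to $x_q$, and put $\sigma(j)=\delta^2|Df^{j-1}(c)|$, so that $\sigma(j)=\sigma_i/|\varphi_m'(x_j)|$. Lemma \ref{block}(a) and Koebe for $\varphi_m$ give $e_j\gtrsim\min(\ve R,\sigma(j))$. Combining this with \eqref{gradual} and Lemma \ref{block}(b), we obtain for large $\Lambda$ and every good $j$
\begin{equation}\label{small}
\sigma(j)\lesssim e_j<R/\Lambda,\qquad f^j(\gamma)\subset D(x_j,C\sigma(j)).
\end{equation}
The path $f^j(\gamma)$ joins $x_j$ to $x_{j+q}$. Suppose that $k<j$ and that this path lies in $D(y_t,R(k))$. Then $\varphi_k(f^j(\gamma))$ and $f^{j-k}(\gamma)$ are lifts of it which both start at $x_{j-k}$. They coincide, because $f^k$ is locally injective along the first. Hence
\begin{equation}\label{lift}
\varphi_k(x_j)=x_{j-k},\qquad\varphi_k(x_{j+q})=x_{j+q-k}.
\end{equation}

\step{Step 4: $f^q$ is nearly a translation.}
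Put $u(w)=w-\varphi_q(w)$. For a good record with $R(j)\le R'-2\ve R$, we may take $k=q$ in \eqref{lift}. This gives
\begin{equation}\label{usmall}
\varphi_q(x_{j+q})=x_j,\qquad|u(x_{j+q})|\lesssim\sigma(j).
\end{equation}
Moreover, $|\varphi_q'(x_{j+q})|<8$. Otherwise $\varphi_q(D(x_{j+q},\ve R/2))$ would contain $D(x_j,\ve R)$, and $f^q$ would map the latter disk compactly into itself. By Koebe,
$$|u|\lesssim\ve^{-C}R\quad\text{on }D(y_t,R'-2\ve R).$$
On the other hand, $G(y_t)=2^qG(y_{t-q})$. So Lemma \ref{whitney} and admissibility give
$$|u(y_t)|=|y_t-y_{t-q}|\ge\tfrac1{10}\dist(y_t,K)\gtrsim2^{-n}r_t\gtrsim2^{-n}R.$$

Apply Lemma \ref{minmod} after rescaling, with $\lambda\lesssim n$. We obtain a polynomially bounded $L\ge1$, independent of $\Lambda$ and of $(y,r)$, and a round annulus about $y_t$ of width $R/L$, with radii in $[R'-5\ve R,R'-3\ve R]$, on which
$$|u'/u|\le L/R,\qquad|u|\ge Re^{-L}.$$

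The middle third of the annulus contains at least $\Lambda^{1/2}/(CL)$ points $x_j$, with $j$ good, whose radii $R(j)$ differ pairwise by at least $R\Lambda^{-1/2}$. The annulus is covered by $CL^2$ squares of side $R/(1000L)$. We now fix $\Lambda=C(PL)^6$. Then two of these points, $x_j$ and $x_{j'}$ with $j<j'$, lie in the same square. In particular,
$$R(j')\le R(j)-R\Lambda^{-1/2}.$$

Put $Q=D(x_j,R/(100L))$, $u_0=u(x_j)$ and $\sigma=\sigma(j)$. On the concentric disk $2Q$ we have $|u/u_0-1|\le1/40$. By \eqref{small} and \eqref{usmall},
$$Re^{-L}\le|u_0|\lesssim\sigma\lesssim R/\Lambda.$$
By Rouch\'e's theorem, each $x\in Q$ equals $\varphi_q(w)$ for some $w\in2Q$. Then $f^q(x)-x=u(w)$. Thus the polynomial $V(z)=f^q(z)-z$ satisfies
\begin{equation}\label{flat}
|V(x)-u_0|\le|u_0|/40\qquad\text{for }x\in Q.
\end{equation}

\step{Step 5: pulling back the translation.}
Let $\Delta=D(y_t,R(j))$ and $\varphi=\varphi_j$. For $x\in\Delta$ write $d(x)=\dist(x,\partial\Delta)$. The set $Q'=\{x\in Q\cap\Delta:\ d(x)>2|u_0|\}$ is convex and contains $x_{j'}$, and $f^q(Q')\subset\Delta$. We claim that
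$$\varphi\circ f^q=f^q\circ\varphi\qquad\text{on }Q'.$$
Indeed, both sides become $f^q$ after composition with $f^j$. They agree at $x_{j'}$, by \eqref{lift} applied to the record $j'$ with $k=j$. Since $f^j$ is injective near their common value, they agree near $x_{j'}$, and hence on $Q'$.

Consequently $V(\varphi(x))=\varphi(x+V(x))-\varphi(x)$. By \eqref{flat} and Koebe, there is an absolute constant $C_1$ such that
\begin{equation}\label{field}
\Big|\frac{V(\varphi(x))}{\varphi'(x)}-u_0\Big|\le\frac{|u_0|}{10}\qquad\text{for }x\in Q\cap\Delta\text{ with }d(x)\ge C_1|u_0|.
\end{equation}

\step{Step 6: the rest of the list.}
Choose an absolute constant $C_2\ge4$ with $(C_2-1)\sigma\ge2C_1|u_0|$. Let $x^0$ be the point of $[x_j,y_t]$ at distance $C_2\sigma$ from $x_j$. By \eqref{small}, $\psi_j$ is univalent on $D(x_j,\sigma/C)$. It agrees with $\varphi_{j-1}$ on the part of this disk in $\Delta$, and $|\psi_j'(x_j)|=\delta^2/\sigma$. Koebe, applied first in this disk and then in $\Delta$, gives
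$$|\varphi_{j-1}(x^0)-c|\lesssim\delta^2,\qquad|\varphi_{j-1}'(x^0)|\asymp\delta^2/\sigma.$$
Taking a square root, we get $|\varphi(x^0)|\lesssim\delta$ and $|\varphi'(x^0)|\gtrsim\delta/\sigma$. Hence, for a suitable absolute constant $C_3$, the set $\varphi(D(x^0,\sigma))$ contains a point $w$ of the finite grid
$$\mathcal N=\frac{\delta}{C_3}(\ZZ+i\ZZ)\cap D(0,C_3\delta).$$

Choose a hundredth root of unity $\omega$ such that $\omega u_0$ makes an angle at most $\pi/100$ with $y_t-x_j$. Let $\zeta(s)$, for real $s\ge0$, solve
$$\zeta'=\omega V(\zeta),\qquad\zeta(0)=w.$$
Put $x(s)=\varphi^{-1}(\zeta(s))$. As long as $x(s)$ stays in the region of \eqref{field}, we have $|x'(s)-\omega u_0|\le|u_0|/10$, and therefore
$$d(x(s))\ge(C_2-1)\sigma+\tfrac12s|u_0|,\qquad|x(s)-x_j|\le(C_2+1)\sigma+\tfrac{11}{10}s|u_0|.$$
These bounds keep $x(s)$ in that region for $s|u_0|\le R/(200L)$.

Let $\beta$ be the integer with $R/(400L)<2^\beta|u_0|\le R/(200L)$. Then $0\le\beta\le2L$. Put
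$$p=\zeta(2^\beta),\qquad\varsigma=2^\beta|V(p)|.$$
The point $x=x(2^\beta)$ satisfies $\varphi(x)=p$ and $d(x)\gtrsim R/L$. By \eqref{field}, $\varsigma\asymp|\varphi'(x)|R/L$. Since $\varphi(y_t)=y_{t-j}$ and $R|\varphi'(y_t)|\asymp r_{t-j}$, Koebe in $\Delta$ gives
$$|y_{t-j}-p|\lesssim L^2r_{t-j},\qquad L^{-2}\lesssim\varsigma/r_{t-j}\lesssim L^2.$$
This is \eqref{goal} with $k=t-j$.

The pair $(p,\varsigma)$ is determined by the block, the point $w\in\mathcal N$, the root $\omega$ and the integer $\beta$. There are at most $CPL$ such choices. We add all the resulting pairs to the list, and the proof is complete.
\end{proof}

\subsection*{The circuit}

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $c$ is hyperbolic, then $J_c$ is poly-time \cite{Br1,Ret}. A point at distance at least $2^{-n}$ from $J_c$ reaches a fixed neighborhood of $\infty$ or of the attracting cycle in $O(n)$ iterations. So $K_c$ is poly-time as well, and it has polynomial-size circuits.

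Let $c$ be non-hyperbolic. We describe a polynomial-time procedure which estimates $\dist(z,K)$ with the help of a table of polynomially bounded length. This suffices, since such a procedure can be simulated by a circuit of polynomially bounded size.

\step{The table.}
Take $\cS$ and $N$ from Proposition \ref{stations}, discard the disks that are never used, and add $S_0=D(0,8)$. Every station $S$ has $\rad S\lesssim N$ and lies within $C\rad S$ of $K$. Give each station the affine coordinate in which it is the unit disk. Put $r_S=\rad S/(C_4N)$, where $C_4$ is a large absolute constant.

The \emph{nodes} of $S$ are the points of a square grid of mesh $r_S/8$ in $2S$. A node $v$ is of one of three kinds.
\begin{itemize}
\item It is \emph{terminal} if $\dist(v,K)\ge r_S/2$. We store $\dist(v,K)/\rad S$, up to a factor of $2$.
\item It is \emph{active} if it is not terminal and $(y,r_S)$ is admissible for some $y\in D(v,r_S/4)$. We choose such a $y$, and the corresponding $k$ and $S'\in\cS$. We store the name of $S'$ and a Taylor polynomial at $v$ of the map $f^k:D(v,r_S)\to S'$, written in the coordinates of $S$ and $S'$.
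\item Otherwise it is \emph{dead}.
\end{itemize}
The Taylor polynomials have degree $Cn\log(2N)$, and their coefficients have polynomially many binary digits. Neither the integers $k$ nor the positions of the stations need to be stored.

\step{The procedure.}
Given $z\in S_0$, start in the station $S_0$ and repeat the following at most $n+4$ times.
\begin{itemize}
\item[(I)] Find a node $v$ of the current station $S$ within $r_S/4$ of the current point.
\item[(II)] If $v$ is active, apply the stored map, record its derivative, and pass to $S'$.
\item[(III)] If $v$ is dead, stop and report failure. If $v$ is terminal, stop and output the stored number divided by the modulus of the product of the recorded derivatives.
\end{itemize}
If the procedure has not stopped by then, it reports failure.

In station coordinates, the stored maps are used on one quarter of a disk of radius $1/(C_4N)$ which they send into the unit disk. So their Taylor series converge geometrically, and their first two derivatives are polynomially bounded. By Koebe and Proposition \ref{stations}, their first derivatives have modulus at least $C_4/C$. Errors are therefore multiplied by a polynomially bounded factor in each round. A working precision of $Cn\log(2N)$ digits is enough to follow the true orbit of $z$, and to compute the product of the derivatives up to a factor of $2$.

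\step{Termination.}
Suppose $\dist(z,K)\ge2^{-n}$. Let $y'$ be the current point and $\theta=\dist(y',K)/\rad S$. Initially $\theta\ge2^{-n-3}$. While this inequality holds, a non-terminal node chosen in (I) is active, because $(y',r_S)$ is admissible. The stored map $f^k$ is univalent on $D(y',3r_S)$, and $\dist(y',K)<r_S$. So Koebe gives
$$\frac{\dist(f^k(y'),K)}{\rad S'}\gtrsim\frac{|Df^k(y)|\,\dist(y',K)}{\rad S'}\ge\frac{\dist(y',K)}{Nr_S}=C_4\theta.$$
For large $C_4$, the ratio $\theta$ at least doubles in each round. As $\theta<1$ at a non-terminal node, a terminal node is reached in time.

\step{Correctness.}
Suppose that the procedure, started at any $z$, reaches a terminal node $v$ at the point $f^T(z)$. Then $\dist(f^T(z),K)\asymp\dist(v,K)$, and either $T=0$ or $f^T(z)\in X_{-1}$. By Lemma \ref{whitney}, the output is within an absolute factor $C_5$ of $\dist(z,K)$.

To decide a pixel $z$, run the procedure for precision $2^{-n-1}$ at all points of a grid of mesh about $2^{-n}/(10C_5^2)$ in $D(z,\frac32\cdot2^{-n})$. The number of these points is bounded. Answer $0$ if every run gives an output of at least $2^{-n-1}/C_5$, and answer $1$ otherwise. If $\dist(z,K)\ge2\cdot2^{-n}$, all runs give such an output. If $\dist(z,K)\le2^{-n}$, some grid point is closer to $K$ than $2^{-n-1}/C_5^2$, and its run does not.
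\end{proof}

\section{Conclusion}

We have shown that all the information needed to draw a quadratic filled Julia set quickly fits into a short table. We record three consequences.

The first is purely geometric. The set $K_c$ depends discontinuously on $c$, and each parabolic implosion introduces a new parameter, the Lavaurs phase, into the Hausdorff limits. Nevertheless, the number of essentially different pictures is small. For arbitrary compact subsets of a square, the corresponding number is doubly exponential in $n$.

\begin{prop}
The family of all non-hyperbolic sets $K_c$ is covered by $2^{Cn^C}$ balls of radius $2^{-n}$ in the Hausdorff metric.
\end{prop}

\begin{proof}
There are $2^{O(s\log s)}$ circuits of size at most $s$. Two sets drawn by the same circuit with precision $2^{-n-2}$ are within Hausdorff distance $2^{-n}$ of each other.
\end{proof}

The second concerns the classification by hardness. Although the time complexity of $K_c$ can be arbitrarily high, its pictures are of little use for solving other problems.

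\begin{prop}
Suppose that, for some $c$, satisfiability can be decided in polynomial time given access to any family of functions drawing $K_c$. Then the polynomial hierarchy collapses to its second level.
\end{prop}

\begin{proof}
Answering the queries with the circuits of Theorem \ref{mainthm} gives $\mathrm{NP}\subset\mathrm{P/poly}$. The conclusion is then the Karp--Lipton theorem; see \cite{AB}.
\end{proof}

The third shows that the lower bounds of \cite{RY,DY3} depend on the normal form in which the polynomial is given to the machine.

\begin{prop}
For every $c$ there is a dense set of $a\in\CC$ such that the conjugate polynomial $f_c(z-a)+a$ has a poly-time filled Julia set.
\end{prop}

\begin{proof}
Write self-delimiting descriptions of the circuits for $K_c$ one after another, as a sequence of digits $\epsilon_i\in\{1,2\}$, $i>i_0$. Put $a=a_0+\sum_{i>i_0}\epsilon_i4^{-i}$ with $a_0$ dyadic. Such numbers are dense. The linear coefficient of the conjugate polynomial is $-2a$, and an approximation of $a$ within $4^{-i-2}$ determines the digits up to $\epsilon_i$. So a machine can read any of the circuits from its oracle in time polynomial in the precision parameter.

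The filled Julia set of the conjugate is $K_c+a$. To decide a pixel $z$, evaluate the circuit for precision $2^{-n-3}$ at its pixels within $\frac54\cdot2^{-n}$ of a $2^{-n-4}$-approximation of $z-a$. Answer $1$ if any of the values is $1$.
\end{proof}

Two cases remain open. We do not know whether the Julia set $J_c$ itself has polynomial-size circuits when there is a Siegel disk; these are the only quadratic Julia sets that can be non-computable \cite{BY1,BY2}. Our proof uses the disjointness of the images of an escaping disk, both in Theorem \ref{depththm} and in the lower bound for $|u(y_t)|$, and this fails inside a rotation domain. We also do not treat polynomials of higher degree, where the proof of Theorem \ref{depththm} would have to account for area lost at other critical points. We expect Theorem \ref{mainthm} to hold in every degree.

\end{document}
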